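\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\usepackage[bookmarks=false]{hyperref}

\def\defn#1{{\sf #1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Essential automorphisms of a building}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E42; Secondary 20F55, 20F67}
\keywords{Buildings, Coxeter groups, outward roots, rank rigidity}

\begin{document}

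\begin{abstract}
We show that a group acting on a building of irreducible, non-spherical and non-affine type stabilizes a proper residue, fixes a point at infinity or contains a contracting isometry. This confirms a conjecture of Caprace and Fujiwara.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $W$ be an irreducible Coxeter group which is neither finite nor affine. An element of $W$ lying in no proper parabolic subgroup, such as a Coxeter element, acts on the Davis complex as a contracting isometry \cite[Section 4]{CF}. In 2008 Caprace and Fujiwara conjectured the following form of rank rigidity \cite[Conjecture 1.6]{CF}: a group which acts on a building of type $W$ without fixing a point at infinity either stabilizes a proper residue or contains a contracting isometry. They found contracting isometries in Weyl-transitive groups, and they verified the conjecture for locally finite buildings when $W$ is hyperbolic relative to virtually abelian subgroups \cite[Proposition 1.7]{CF}. Subgroups of $W$ itself were treated by Caprace and Marquis \cite{CM}. Rank rigidity for CAT(0) cube complexes, which include the right-angled buildings, is due to Caprace and Sageev \cite{CS}. For groups with full limit set in a proper CAT(0) space there are the criteria of Ballmann and Buyalo \cite{BaBu}. To our knowledge the general case has remained open.

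Here we prove the conjecture in a sharper form. Call an automorphism of a building \defn{essential} if it stabilizes no proper residue.

\begin{theorem}\label{thm:main}
Let $(W,S)$ be an irreducible Coxeter system of finite rank which is neither finite nor affine. Let $X$ be a building of type $(W,S)$ and $G$ a group of automorphisms of $X$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $G$ stabilizes a proper residue.
\item $G$ contains an essential element which is a contracting isometry.
\item $G$ is not finitely generated, each of its finitely generated subgroups fixes a point, and $G$ fixes a point at infinity.
\end{enumerate}
\end{theorem}

\noindent
The building need not be locally finite, and the action need not be proper or cocompact.

Our starting point is the computation of the centralizer of a Coxeter element $c$ by Hollenbach and Wegener \cite{HW}. They let the centralizer permute the outward roots of $c$, a notion due to Krammer \cite{Kra}. An element which does not shift these roots is trapped in proper parabolic subgroups, and these are rigid under conjugation. We replace the infinite word $ccc\cdots$ by an arbitrary infinite reduced word containing every generator infinitely often, and we replace the centralizer by the stabilizer of the corresponding end of the building. Three further ideas are borrowed: limits of normalized roots \cite{HLR}, the combinatorial sectors of Caprace and Lécureux \cite{CLe}, and the use of a stationary measure to detect reducibility, as in the work of Kaimanovich and Masur on mapping class groups \cite{KM}.

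\medskip

Section \ref{sec:Cox} collects what we need about Coxeter groups and develops outward roots for infinite words. Section \ref{sec:Build} deals with residues and ends of buildings. Theorem \ref{thm:main} is proved in Section \ref{sec:Proof}. Section \ref{sec:Outlook} draws consequences for buildings of arbitrary type.

\section{Coxeter groups}\label{sec:Cox}

\subsection{Generalities}
Until the end of Section \ref{sec:Proof}, the system $(W,S)$ is as in Theorem \ref{thm:main}. Our general reference is \cite{BB}.

Let $V$ be the geometric representation of $W$, with basis $(\alpha_s)_{s\in S}$, invariant form $B$ and root system $\Phi=\Phi^+\sqcup-\Phi^+$. The sum of the coordinates of $\beta\in V$ is denoted by $\hgt(\beta)$. For $w\in W$ put
\[
N(w)=\{\beta\in\Phi^+\mid w^{-1}\beta\in-\Phi^+\}.
\]
Then $\ell(v^{-1}w)=|N(v)\mathbin{\triangle}N(w)|$ and $N(vw)\subseteq N(v)\cup vN(w)$. We write $v\le w$ if $N(v)\subseteq N(w)$, or equivalently if $\ell(w)=\ell(v)+\ell(v^{-1}w)$. Two elements with a common upper bound in this \defn{weak order} have a least upper bound.

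A finite or infinite reduced word $\omega=s_1s_2\cdots$ has prefixes $w_j=s_1\cdots s_j$ and roots $\beta_j=w_{j-1}\alpha_{s_j}$. We have $N(w_j)=\{\beta_1,\dots,\beta_j\}$, and we put $N(\omega)=\bigcup_jN(w_j)$. The vector $\beta_j-\alpha_{s_j}$ is a combination of $\alpha_{s_1},\dots,\alpha_{s_{j-1}}$. Hence $N(\omega)$ spans the same subspace as the $\alpha_s$ with $s$ occurring in $\omega$.

For $\beta\in\Phi^+$ let $H_\beta=\{w\in W\mid\beta\in N(w)\}$. Two positive roots $\beta,\gamma$ \defn{cross} if $|B(\beta,\gamma)|<1$. We use the following standard facts.
\begin{enumerate}[label=(C\arabic*)]
\item Let $\beta,\gamma\in\Phi^+$. If $B(\beta,\gamma)\ge1$, then one of $H_\beta$, $H_\gamma$ contains the other. If $B(\beta,\gamma)\le-1$, then $H_\beta\cap H_\gamma=\emptyset$. See \cite{BH}.
\item The form $B$ takes finitely many values on crossing pairs \cite[Section 4.5]{BB}.
\item Only finitely many positive roots have height below a given bound \cite[Section 2]{HLR}.
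\item No non-zero vector with non-negative coordinates lies in the radical of $B$. Otherwise the irreducible system $(W,S)$ would be affine \cite[Chapter 4]{Kac}.
\end{enumerate}

\subsection{Crossing roots}
We call $A\subseteq\Phi^+$ \defn{ample} if $A\setminus F$ spans $V$ for every finite set $F$. An ample set contains arbitrarily many pairwise disjoint bases of $V$.

\begin{lemma}\label{lem:cross}
There is a constant $L$, depending only on $(W,S)$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $A\subseteq\Phi^+$ spans $V$, then at most $L$ positive roots cross every member of $A$.
\item If $A$ is ample, then at most $L$ positive roots cross all but finitely many members of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $V$ in $A$. If $\gamma$ crosses its members, then by (C2) the number of possibilities for the linear form $B(\gamma,\cdot)$ is bounded in terms of $(W,S)$. For (a) it remains to see that this form determines $\gamma$. Suppose that $\gamma_0\ne\gamma_1$ are roots and that $\eta=\gamma_1-\gamma_0$ lies in the radical. Put $\gamma_k=\gamma_0+k\eta$. If $\gamma_{k-1}$ and $\gamma_k$ are roots, then so is $\gamma_{k+1}=-s_{\gamma_k}\gamma_{k-1}$. Thus $\gamma_k\in\Phi$ for all $k\ge0$, so $\eta$ or $-\eta$ has non-negative coordinates. This contradicts (C4).

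If $L+1$ roots were as in (b), removing finitely many members from $A$ would contradict (a).
\end{proof}

\subsection{Conjugacy of standard parabolic subgroups}
For $J\subseteq S$ let $J^\perp$ be the set of $s\in S\setminus J$ which commute with all of $J$. If $J\ne\emptyset,S$, then $J\cup J^\perp\ne S$ by irreducibility. The next lemma is well known.

\begin{lemma}\label{lem:conj}
Let $J,K\subseteq S$, and assume that no connected component of $J$ is spherical. If $w\in W$ maps $\{\alpha_s\mid s\in K\}$ onto $\{\alpha_s\mid s\in J\}$, then $K=J$ and $w\in W_{J^\perp}$.
\end{lemma}

\begin{proof}
By \cite{Deo} and \cite[Section 3.1]{Kra}, the element $w$ is a product of elementary elements $\nu(I,s)$ along a path from $J$ to $K$ in Krammer's graph; see also \cite[Section 2.4]{HW}. An edge with label $s$ leaves $J$ only if the component of $J\cup\{s\}$ containing $s$ is spherical. This forces $s\in J^\perp$. Then $\nu(J,s)=s$ and the edge returns to $J$.
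\end{proof}

\subsection{Outward roots}
An infinite reduced word $\omega$ is \defn{full} if every $s\in S$ occurs in it infinitely often. The roots $\beta_j$ with $j>i$ are the images under $w_i$ of the roots of $s_{i+1}s_{i+2}\cdots$. Therefore $\omega$ is full if and only if $N(\omega)$ is ample.

Let $\omega$ be full. A positive root is \defn{parallel} to $\omega$ if it crosses infinitely many members of $N(\omega)$. We write $\Par(\omega)$ for the set of these roots, and we call
\[
\Out(\omega)=N(\omega)\setminus\Par(\omega)
\]
the set of \defn{outward roots} of $\omega$. The model is the word $ccc\cdots$ for a standard Coxeter element $c$. It is reduced by \cite{Spe}, and by \cite[Section 2.5]{HW} its roots are the positive outward roots of $c$ in Krammer's sense.

\begin{proposition}\label{prop:out}
Let $\omega$ be a full word and let $\xi$ be an accumulation point of the vectors $\beta_j/\hgt(\beta_j)$.
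\begin{enumerate}[label=(\alph*)]
\item We have $|\Par(\omega)|\le L$, and a parallel root crosses all but finitely many members of $N(\omega)$.
\item We have $\Out(\omega)=\{\gamma\in\Phi^+\mid B(\gamma,\xi)>0\}$ and $\Par(\omega)=\{\gamma\in\Phi^+\mid B(\gamma,\xi)=0\}$.
\item If $\gamma\in\Out(\omega)$, then $H_\beta\subseteq H_\gamma$ for all but finitely many $\beta\in N(\omega)$.
\item There is a full word $\omega'$ with $N(\omega')=\Out(\omega)$.
\item If $\omega''$ is full and $N(\omega'')\subseteq N(\omega)$, then $\Par(\omega'')=\Par(\omega)$ and $\Out(\omega'')=\Out(\omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ and $Z$ be the sets of $\gamma\in\Phi^+$ with $B(\gamma,\xi)>0$ and $B(\gamma,\xi)=0$, respectively. By (C3) we have $\hgt(\beta_j)\to\infty$. We also record two consequences of (C1). Any two members $\beta,\beta'$ of $N(\omega)$ satisfy $B(\beta,\beta')>-1$. For fixed $\gamma\in\Phi^+$, the inequality $B(\gamma,\beta_j)\ge1$ implies $H_{\beta_j}\subseteq H_\gamma$ for all but finitely many $j$, because $H_\gamma\subseteq H_{\beta_j}$ requires $\beta_j\in N(s_\gamma)$.

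\emph{Step 1: $P\subseteq N(\omega)\subseteq P\cup Z$.} If $\gamma\in P$, then $B(\gamma,\beta_j)\ge1$ for infinitely many $j$. So $w_j\in H_{\beta_j}\subseteq H_\gamma$ for some $j$, and $\gamma\in N(\omega)$. If $\gamma\in N(\omega)$, then $B(\gamma,\beta_j)>-1$ for all $j$, whence $B(\gamma,\xi)\ge0$.

\emph{Step 2: there is a full word $\omega'$ with $N(\omega')\subseteq P$.} Put $\xi_j=w_j^{-1}\xi\ne0$. This vector has non-negative coordinates, since $w_j^{-1}\beta_i\in\Phi^+$ for $i>j$. Moreover
\[
\xi_j=\xi_{j-1}-2B(\alpha_{s_j},\xi_{j-1})\,\alpha_{s_j},\qquad B(\alpha_{s_j},\xi_{j-1})=B(\beta_j,\xi)\ge0 .
\]
So the coordinates are non-increasing in $j$, the vectors $\xi_j$ have a limit $\xi_\infty$, and $B(\alpha_{s_j},\xi_{j-1})\to0$. As $\omega$ is full, $\xi_\infty$ lies in the radical. By (C4) it is zero.

Let $S_0$ be the set of $s\in S$ for which the $s$-coordinate of $\xi_j$ is eventually zero. For $s\in S_0$ choose a large $j$ with $s_j=s$. Then $B(\alpha_s,\xi_{j-1})\ge0$ forces the coordinates of $\xi_{j-1}$ at all neighbours of $s$ in the Coxeter diagram to vanish. So these neighbours lie in $S_0$. The diagram is connected and $S_0\ne S$, hence $S_0=\emptyset$. Thus each coordinate stays positive and tends to zero, and so it decreases strictly infinitely often.

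Let $\omega'=s_1's_2'\cdots$ be obtained from $\omega$ by deleting the letters $s_j$ with $B(\beta_j,\xi)=0$. We have just shown that it contains each generator infinitely often. A deleted letter $s_j$ fixes $\xi_{j-1}$. Therefore all the roots $\beta_i'=s_1'\cdots s_{i-1}'\alpha_{s_i'}$ satisfy $B(\beta_i',\xi)>0$. If $\omega'$ were not reduced, two of these roots would be opposite, which is impossible. This proves Step 2. In particular $P$ is ample.

\emph{Step 3: each $\gamma\in Z$ crosses all but finitely many members of $N(\omega)$.} Let $\beta\in P\setminus N(s_\gamma)$. Then $s_\gamma\beta$ is positive and $s_\gamma\xi=\xi$, so $s_\gamma\beta\in P\subseteq N(\omega)$. It follows that
\[
-1<B(\beta,s_\gamma\beta)=1-2B(\beta,\gamma)^2,
\]
so $\beta$ crosses $\gamma$. Lemma \ref{lem:cross} now gives $|Z|\le L$. By Step 1 the set $N(\omega)\setminus P$ is finite, and Step 3 follows.

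Let $\gamma$ be parallel to $\omega$. Choose an accumulation point of the normalized roots $\beta_j$ which cross $\gamma$. It is orthogonal to $\gamma$, and Step 3 for this accumulation point proves the second half of (a). Consequently $\gamma$ is orthogonal to every accumulation point. So $\Par(\omega)=Z$ and $\Out(\omega)=P$, which completes (a) and (b).

A root $\gamma\in\Out(\omega)$ satisfies $B(\gamma,\beta)\ge1$ for all but finitely many $\beta\in N(\omega)$, which gives (c). If $\omega''$ is as in (e), then (c) yields $\beta\in N(\omega'')$ with $H_\beta\subseteq H_\gamma$, so $\gamma\in N(\omega'')$. Hence $\Out(\omega)\subseteq N(\omega'')$. For $\omega''=\omega'$ this proves (d). In general $\Par(\omega'')=\Par(\omega)$ by (a), and (e) follows.
\end{proof}

For $\gamma\in\Phi$ let $\varepsilon_\omega(\gamma)\in\{1,0,-1\}$ be the sign of $B(\gamma,\xi)$. By (b), this function depends only on $N(\omega)$. If $\omega$ consists of a reduced expression for $w$ followed by a word $\omega''$, then $w$ maps the roots of $\omega''$ to the later roots of $\omega$. Therefore
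\begin{equation}\label{eq:shift}
\varepsilon_{\omega''}(\gamma)=\varepsilon_\omega(w\gamma)\qquad(\gamma\in\Phi).
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\omega$ be full and $\gamma\in\Out(\omega)$. There is an index $j$ such that, for all $v,w\in W$,
\[
w\ge w_j\ \text{ and }\ |N(v)\cap N(w)|>j+L\quad\Longrightarrow\quad\gamma\in N(v).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:out}(c) we can choose $j$ such that $N(w_j)$ contains a basis $A$ of $V$ with $H_\beta\subseteq H_\gamma$ for all $\beta\in A$. Suppose that $w\ge w_j$ and $\gamma\notin N(v)$. Let $\beta\in A$, and let $\beta'\in N(v)\cap N(w)$ lie outside $N(w_j)$. Then
\[
w_j\in H_\beta\setminus H_{\beta'},\qquad v\in H_{\beta'}\setminus H_\beta,\qquad w\in H_\beta\cap H_{\beta'} .
\]
By (C1), $\beta'$ crosses $\beta$. There are at most $L$ such roots $\beta'$ by Lemma \ref{lem:cross}.
\end{proof}

\section{Buildings}\label{sec:Build}

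\subsection{Generalities}
We regard a building $X$ of type $(W,S)$ as a set of chambers with a Weyl distance $\delta\colon X\times X\to W$, as in \cite[Chapter 5]{AB}. Put $d=\ell\circ\delta$ and fix a chamber $o$. A residue of type $J$ has \defn{rank} $|J|$ and is \defn{proper} if $J\ne S$. Residues of rank one are \defn{panels}. Automorphisms may permute the types by a diagram automorphism, and the type-preserving ones form a subgroup of finite index.

Let $[x,y]$ be the set of chambers on minimal galleries from $x$ to $y$. The map $z\mapsto\delta(x,z)$ is a bijection from $[x,y]$ onto $\{w\in W\mid w\le\delta(x,y)\}$. For any three chambers we have $\delta(x,z)=\delta(x,y)v$ with $\ell(v)\le d(y,z)$. So the Gromov product $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ satisfies
\begin{equation}\label{eq:gromov}
(y|z)_x\le|N(\delta(x,y))\cap N(\delta(x,z))| .
\end{equation}
For a residue $R$ and a chamber $x$, the projection $\proj_Rx\in R$ lies in $[x,z]$ for every $z\in R$. If $R,R'$ have types $J,K$ and $w$ is the shortest element of $\delta(R,R')$, then $\proj_RR'$ is a residue of type $J\cap wKw^{-1}$ \cite[Section 5.3]{AB}.

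Points and points at infinity refer to the Davis realization of $X$, a complete finite-dimensional CAT(0) space \cite{Dav}. A group with bounded orbits fixes a point and hence stabilizes a spherical residue. Each automorphism is elliptic or hyperbolic \cite{Bri}. A hyperbolic one is \defn{contracting} if it has an axis such that the balls disjoint from this axis have projections to it of uniformly bounded diameter. We need one implication of a theorem of Caprace and Fujiwara.

\begin{theorem}[{\cite[Theorem 5.1]{CF}}]\label{thm:CF}
A type-preserving hyperbolic automorphism of $X$ which is not contracting stabilizes a residue with Weyl group $W_I\times W_J$, where either both factors are infinite, or $W_I$ is affine and $W_J$ is finite.
\end{theorem}

Such a residue is proper, and so is a spherical one. Hence type-preserving essential automorphisms are contracting.

\subsection{Proper residues}
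Let $R$ be a residue of type $J$. Its \defn{envelope} $\Env(R)$ is the residue of type $J\cup J^\perp$ containing $R$. It is proper if $J\ne\emptyset,S$. Two residues of type $J$ with the same envelope are parallel copies of one factor of a product, so their Hausdorff distance equals their distance. Note also that deleting the spherical components of $J$ gives subresidues of $R$ whose Hausdorff distance from $R$ is bounded in terms of $J$.

\begin{lemma}\label{lem:res}
Let $R$ and $R'$ be residues.
\begin{enumerate}[label=(\alph*)]
\item A chamber within distance $k$ of both $R$ and $R'$ is within distance $3k$ of $\proj_RR'$.
\item Suppose that $R$ and $R'$ have the same rank, and that the type of $R$ has no spherical component. Then $\proj_RR'$ has smaller rank than $R$, or $\Env(R')=\Env(R)$.
\item If $R$ is proper and $x,y$ are within distance $k$ of $R$, then $N(\delta(x,y))$ does not contain $2k+1$ pairwise disjoint bases of $V$.
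\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z\in R$ and $z'\in R'$ be within distance $k$ of the chamber. Since $\proj_Rz'\in[z',z]$, we have $d(z,\proj_Rz')\le2k$.

(b) Let $J,K$ be the types and $w$ the shortest element of $\delta(R,R')$. If the rank does not drop, then $wKw^{-1}=J$. As $w$ is shortest in $wW_K$, it maps the simple roots of $K$ to those of $J$. Now apply Lemma \ref{lem:conj}.

(c) We have $\delta(x,y)=aub$ with $u\in W_J$, $J\ne S$ and $\ell(a),\ell(b)\le k$. Then $N(aub)\subseteq N(a)\cup aN(u)\cup auN(b)$, and $aN(u)$ lies in a proper subspace of $V$.
\end{proof}

We call a group of automorphisms \defn{confined} if its orbit of $o$ lies in a bounded neighbourhood of a proper residue. A group with a confined subgroup of finite index is confined.

\begin{lemma}\label{lem:confined}
Suppose that all finitely generated subgroups of $G$ are confined. Then $G$ stabilizes a proper residue, or all its finitely generated subgroups have bounded orbits. In particular, a finitely generated confined group stabilizes a proper residue.
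\end{lemma}

\begin{proof}
For a finitely generated $H\le G$, let $r(H)<|S|$ be the least rank of a residue having $Ho$ in a bounded neighbourhood. Choose $H$ with $r=r(H)$ maximal. If $r=0$, the second alternative holds. Otherwise let $R$ be a residue of rank $r$ for $H$. By minimality its type has no spherical component.

Let $g\in G$ and $H'=\langle H,g\rangle$. Then $r(H')=r$. Let $R'$ be a residue of rank $r$ for $H'$. The set $Ho\subseteq H'o=gH'o$ lies in bounded neighbourhoods of $R$, $R'$ and $gR'$. By Lemma \ref{lem:res}(a), (b) and the minimality of $r$, these three residues have the same envelope. Hence $g\Env(R)=\Env(gR')=\Env(R)$, and $\Env(R)$ is proper.
\end{proof}

\subsection{Ends}\label{sec:ends}
Since $X$ need not be locally finite, we take limits in an ultrapower. Let $p$ be an ultrafilter on an index set. Let $X^*$ be the set of families $(y_i)$ of chambers, two families being identified if they agree for $p$-almost all $i$. We call them \defn{limit points}. A relation between limit points is said to hold if it holds for $p$-almost all $i$. A family of real numbers is \defn{unbounded} if it exceeds each constant for $p$-almost all $i$.

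Let $X'\subseteq X^*$ consist of the $x$ for which $d(o,x_i)$ is not unbounded. For $x,x'\in X'$ the element $\delta(x_i,x_i')$ takes one value for $p$-almost all $i$, because balls in $W$ are finite. The axioms of a building hold coordinatewise. So $X'$ is a building of type $(W,S)$ containing $X$. Automorphisms of $X$ act on $X'$ and on $X^*$.

For $x\in X'$ and $y\in X^*$ define the \defn{sector}
\[
Q(x,y)=\{z\in X'\mid z\in[x,y]\}.
\]
Via $\delta(x,\cdot)$ it is identified with $\{w\in W\mid w\le\delta(x,y)\}$. This is a countable directed lower set for the weak order. Hence there is a finite or infinite reduced word $\omega(x,y)$ whose prefixes are cofinal in it. The set $N(x,y)=N(\omega(x,y))$ does not depend on the choice of the word. If $z\in Q(x,y)$, then $Q(z,y)$ consists of the members of $Q(x,y)$ above $z$. In that case we may take for $\omega(x,y)$ a reduced expression for $\delta(x,z)$ followed by $\omega(z,y)$.

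For a panel $\sigma$ of $X'$, the chamber $\proj_\sigma y$ lies in $Q(x,y)$ for all $x\in\sigma$. By directedness and induction along a gallery, any two sectors $Q(x,y)$ and $Q(x',y)$ meet. Let $R(x,y)$ be the smallest residue of $X'$ containing $Q(x,y)$. Its type is the set of letters of $\omega(x,y)$. As $z$ runs through the prefixes of $\omega(x,y)$, the residues $R(z,y)$ decrease, and such a $z$ eventually lies in any given sector $Q(x',y)$. So they stabilize at
\[
R(y)=\bigcap_{x'\in X'}R(x',y).
\]
The type of $R(y)$ is the set of letters occurring infinitely often in $\omega(x,y)$. We call $y$ \defn{full} if $R(y)=X'$, that is, if $\omega(x,y)$ is full for some, and then for every, $x\in X'$.

Let $y$ be full. We write $\Out(x)$, $\Par(x)$ and $\varepsilon_x$ for the data attached to $\omega(x,y)$. By \eqref{eq:shift},
\begin{equation}\label{eq:sign}
\varepsilon_z(\gamma)=\varepsilon_x(\delta(x,z)\gamma)\qquad\text{for }z\in Q(x,y),\ \gamma\in\Phi .
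\end{equation}
A panel $\sigma$ of type $s$ is \defn{active} if $\varepsilon_x(\alpha_s)\ne0$ for $x\in\sigma$. By \eqref{eq:sign} with $z=\proj_\sigma y$, this does not depend on $x$. In an active panel we call $\proj_\sigma y$ the \defn{preferred} chamber. It has $\varepsilon_x(\alpha_s)=-1$, and the other chambers of the panel have $\varepsilon_x(\alpha_s)=1$.

Write $y\sim y'$ if $(y|y')_x$ is unbounded. This does not depend on $x\in X'$, and it is not affected by moving $y'$ a bounded distance.

\begin{proposition}\label{prop:ends}
Let $y$ be full and $y\sim y'$. Then $y'$ is full, and $y$ and $y'$ define the same functions $\varepsilon_x$, the same active panels and the same preferred chambers. If moreover $y'\sim y''$, then $y\sim y''$.
\end{proposition}

\begin{proof}
Let $x\in X'$. Let $\omega'$ be a full word with $N(\omega')=\Out(x)$, computed for $y$. By \eqref{eq:gromov} and Lemma \ref{lem:overlap}, every $\gamma\in\Out(x)$ lies in $N(\delta(x,y'))$. So each prefix of $\omega'$ is below $\delta(x,y')$, and $N(\omega')\subseteq N(x,y')$. Thus $N(x,y')$ is ample and $y'$ is full. By Proposition \ref{prop:out}(e), both $y$ and $y'$ have the sign function $\varepsilon_{\omega'}$ at $x$. The sign functions determine the active panels and their preferred chambers.

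Consider the gallery of type $\omega'$ in $Q(x,y)$. By \eqref{eq:sign}, each of its steps goes to the preferred chamber of an active panel. If $y'\sim y''$, then $y''$ has the same preferred chambers as $y$. So this gallery also lies in $Q(x,y'')$, and $(y|y'')_x$ is unbounded.
\end{proof}

An equivalence class of full limit points is called an \defn{end}.

\section{The proof}\label{sec:Proof}

In the following three propositions, $G$ is a finitely generated group of type-preserving automorphisms of $X$. Let $\beta G$ be the compact space of ultrafilters on $G$. For $p\in\beta G$ we use the notation of Section \ref{sec:ends} with index set $G$, and we let $y_p$ be the limit point $(go)_{g\in G}$.

\begin{proposition}\label{prop:nofull}
If no $y_p$ is full, then $G$ is confined.
\end{proposition}

\begin{proof}
Let $\mu$ be a symmetric probability measure on $G$ whose support is a finite generating set. Put $\mu_n=\frac1n\sum_{j=1}^n\mu^{*j}$. Then $\mu_n$ is symmetric and $\|\mu*\mu_n-\mu_n\|_1\le2/n$. For a residue $R$ of $X$ put $A_k(R)=\{g\in G\mid d(go,R)\le k\}$.

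\emph{Step 1: there are $k$ and proper residues $R_n$ of $X$ with $d(o,R_n)\le k$ and $\mu_n(A_k(R_n))\ge\frac12$ for all $n$.}

Let $\nu$ be a weak-$*$ cluster point of $(\mu_n)$ among the Radon probability measures on $\beta G$. Then $\mu*\nu=\nu$, and so $\mu_n*\nu=\nu$ for all $n$. Put $T(p)=\{w\in W\mid w\le\delta(o,y_p)\}$. For $w\in T(p)$ let $J_w(p)$ be the set of letters of the elements $w^{-1}w'$ with $w\le w'\in T(p)$. Let $\rho(p)$ be the least length of an element $w\in T(p)$ for which $|J_w(p)|$ is minimal. For fixed $w$ the condition $w\in T(p)$ is open and closed in $p$. Hence $\rho$ is a finite Borel function.

The set $J_w(p)$ is the type of $R(z,y_p)$, where $z\in Q(o,y_p)$ corresponds to $w$. If it has minimal size, then $z\in R(z,y_p)=R(y_p)$. So $d(o,R(y_p))\le\rho(p)$. Since $T(gp)=\{w\mid w\le\delta(g^{-1}o,y_p)\}$, the same argument gives
\[
d(g^{-1}o,R(y_p))\le\rho(gp)\qquad(g\in G).
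\]
Choose $k$ such that $E=\{p\mid\rho(p)\le k\}$ has $\nu(E)\ge\frac34$. As $\mu_n*\nu=\nu$,
\[
\int_E\mu_n\{g\mid gp\in E\}\,d\nu(p)\ge\nu(E)-\tfrac14\ge\tfrac12 .
\]
So for each $n$ there is $p\in E$ with $\mu_n\{g\mid gp\in E\}\ge\frac12$. The residue $R(y_p)$ is proper. It is within distance $k$ of $o$ and of $g^{-1}o$ for all $g$ in a finite set of $\mu_n$-measure at least $\frac12$. It is represented by a family of proper residues of $X$, and $p$-almost all of them satisfy these finitely many conditions. Since $\mu_n$ is symmetric, any such member can serve as $R_n$.

\emph{Step 2.} Fix a non-principal ultrafilter $\mathcal U$ on $\NN$. Consider sequences $\mathbf R=(R_n)$ of residues of $X$ with $\sup_nd(o,R_n)<\infty$. The type of $\mathbf R$ is the type of $\mathcal U$-almost all $R_n$. Define
\[
m(\mathbf R)=\sup_k\lim_{\mathcal U}\mu_n(A_k(R_n)).
\]
Choose $\mathbf R$ with $m(\mathbf R)>0$ whose type $J$ has minimal size. Then $J\ne S$ by Step 1, and $J$ has no spherical component. Since $\|\mu*\mu_n-\mu_n\|_1\to0$, for each $k$ the function $f_k(g)=\lim_{\mathcal U}\mu_n(A_k(gR_n))$ satisfies
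\begin{equation}\label{eq:harm}
f_k(g)=\sum_{a\in G}\mu(a)f_k(a^{-1}g).
\end{equation}
Letting $k\to\infty$, we see that $f(g)=m(g\mathbf R)$ satisfies the same equation.

Suppose first that $J\ne\emptyset$. Let $H$ be the subgroup of those $g\in G$ which stabilize $\Env(R_n)$ for $\mathcal U$-almost all $n$. For $g\in H$, the Hausdorff distance between $R_n$ and $gR_n$ is bounded along $\mathcal U$. So $f$ is a function on $G/H$. If $gH\ne g'H$, then $\proj_{gR_n}(g'R_n)$ has rank less than $|J|$ for $\mathcal U$-almost all $n$, by Lemma \ref{lem:res}(b). By Lemma \ref{lem:res}(a), these projections stay at bounded distance from $o$, and
\[
A_k(gR_n)\cap A_k(g'R_n)\subseteq A_{3k}\bigl(\proj_{gR_n}(g'R_n)\bigr).
\]
By the minimality of $J$, the $\mu_n$-measure of this intersection tends to $0$ along $\mathcal U$. Hence $\sum_{gH\in G/H}f(gH)\le1$. So $f$ attains its positive maximum on a finite subset of $G/H$. This subset is $G$-invariant by \eqref{eq:harm}. Therefore $H$ has finite index and is finitely generated. For a suitable $n$, its generators all stabilize the proper residue $\Env(R_n)$. Thus $G$ is confined.

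Now suppose that $J=\emptyset$. We may then take $R_n=\{o\}$ for all $n$. Choose $k$ with $\theta=\sup f_k>0$, and put $F=\{g\mid f_k(g)>\theta/2\}$. The sets $A_k(\{go\})$ are disjoint for chambers $go$ at pairwise distance more than $2k$. So $Fo$ lies in a ball about $o$, say of radius $D$. Let $a\in G$, and choose $j$ with $\mu^{*j}(a^{-1})>0$. Iterating \eqref{eq:harm} gives
\[
\mu^{*j}(a^{-1})\,(\theta-f_k(ag))\le\theta-f_k(g)\qquad(g\in G).
\]
Hence there is $g\in F$ with $ag\in F$. Then $d(o,ao)\le d(o,ago)+d(go,o)\le2D$. So $G$ has bounded orbits.
\end{proof}

\begin{proposition}\label{prop:fix}
Suppose that $y_p$ is full and that $G$ has no essential element. Then $G$ fixes the end of $y_p$.
\end{proposition}

\begin{proof}
Fix $a\in G$. For $g\in G$ put $f=ag$, choose a proper residue $R$ stabilized by $f$, and put $r=\proj_Ro$ and $m=d(o,r)$. These objects depend on $g$, and we regard them as families indexed by $g$. The limit point $(fo)=ay_p$ is full, so $d(o,fo)$ is unbounded. Both $o$ and $fo$ have distance $m$ from $R$, and $N(o,ay_p)$ is ample. So $m$ is unbounded by Lemma \ref{lem:res}(c).

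We have $fr\in R$, $d(fo,fr)=m$ and $r\in[o,fr]$. Therefore
\[
(fo|fr)_o\ge\tfrac12d(o,fo)\qquad\text{and}\qquad(fr|r)_o=m .
\]
The same holds with $f^{-1}$ in place of $f$. Hence
\[
ay_p=(fo)\sim(fr)\sim(r)\sim(f^{-1}r)\sim(f^{-1}o).
\]
By Proposition \ref{prop:ends}, all these limit points are full and equivalent. The last one is $(g^{-1}a^{-1}o)_g$, which is at constant distance from $(g^{-1}o)_g$. Thus $ay_p\sim(g^{-1}o)_g$ for every $a\in G$, and in particular $ay_p\sim y_p$.
\end{proof}

The next result takes over the role of the centralizer computation in \cite{HW}. The homomorphism $\chi$ in its proof measures how far an element shifts the outward roots.

\begin{proposition}\label{prop:stab}
If $G$ fixes an end, then $G$ contains an essential element or has bounded orbits.
\end{proposition}

\begin{proof}
Let $\mathcal Y$ be the end and let $y\in\mathcal Y$. The data $\varepsilon_x$, $\Out(x)$ and $\Par(x)$ depend only on $\mathcal Y$, so $\varepsilon_{gx}=\varepsilon_x$ for $g\in G$. For $x\in X'$ put
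\[
b(x)=\lim_p\bigl(d(x,y)-d(o,y)\bigr),\qquad h(x)=b(x)-|N(x,y)\cap\Par(x)| .
\]
Then $|h-b|\le L$. Let $\sigma$ be a panel of type $s$, let $z=\proj_\sigma y$, and let $x\in\sigma\setminus\{z\}$. We have $b(x)=b(z)+1$ and $N(x,y)=\{\alpha_s\}\sqcup sN(z,y)$. By \eqref{eq:sign} it follows that
\begin{equation}\label{eq:height}
h(x)-h(z)=\begin{cases}1&\text{if $\sigma$ is active,}\\0&\text{otherwise.}\end{cases}
\end{equation}
So $\mathcal Y$ determines $h$ up to an additive constant. Consequently there is a homomorphism $\chi\colon G\to\ZZ$ with $h(gx)=h(x)+\chi(g)$ for all $x\in X'$.

First, suppose that $\chi(g)<0$ for some $g\in G$. Then $\lim_p(g^no|y)_o\ge-\frac12b(g^no)$, which tends to infinity with $n$. By \eqref{eq:gromov} and Lemma \ref{lem:overlap}, each root in $\Out(o)$ lies in $N(\delta(o,g^no))$ for all large $n$. Since $\Out(o)$ is ample, Lemma \ref{lem:res}(c) shows that $\langle g\rangle$ is not confined. Hence $g$ is essential.

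Now suppose that $\chi=0$. For $x\in X'$ define
\[
D(x)=\bigcup_{y'\in\mathcal Y}Q(x,y'),\qquad D_n(x)=\{t\in D(x)\mid h(t)=-n\}.
\]
Then $gD_n(x)=D_n(gx)$ for $g\in G$. Let $t\in D(x)$. Then $N(\delta(x,t))\subseteq\Out(x)\cup\Par(x)$. Applying \eqref{eq:sign} and \eqref{eq:height} along a minimal gallery from $x$ to $t$ gives
\begin{equation}\label{eq:count}
h(x)-h(t)=|N(\delta(x,t))\cap\Out(x)|\ge d(x,t)-L .
\end{equation}
So $D_n(x)$ is bounded. It is non-empty for large $n$, as one sees by following $\omega(x,y)$.

We next show that
\begin{equation}\label{eq:D}
t\in D(x)\iff N(\delta(t,x))\cap\Out(t)=\emptyset .
\end{equation}
If $t\in Q(x,y')$ with $y'\in\mathcal Y$, then $N(\delta(t,x))$ is disjoint from $N(t,y')\supseteq\Out(t)$. Conversely, choose a full word $\omega'$ with $N(\omega')=\Out(t)$. For each index $i$, let $y_i'\in[t_i,y_i]$ correspond to the longest prefix of $\omega'$ which is below $\delta(t_i,y_i)$. The length of this prefix is unbounded, so $y'\in\mathcal Y$. If the right side of \eqref{eq:D} holds, then $\delta(x,t)$ followed by any prefix of $\omega'$ is reduced. Hence $t\in Q(x,y')$.

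We claim that any two chambers $x,x'\in X'$ satisfy $D_n(x)=D_n(x')$ for all large $n$. It suffices to treat chambers in a common panel $\sigma$, of type $s$. Let $t\in D(x)$ and $w=\delta(t,x)$. Then $\delta(t,x')\in\{w,ws\}$ and $N(ws)\subseteq N(w)\cup\{w\alpha_s\}$. Moreover $\varepsilon_t(w\alpha_s)=\varepsilon_x(\alpha_s)$ by \eqref{eq:sign}. So \eqref{eq:D} shows that
\[
\varepsilon_x(\alpha_s)\le0\quad\Longrightarrow\quad D(x)\subseteq D(x').
\]
This proves the claim if $\sigma$ is not active. Let $\sigma$ be active with preferred chamber $z$, and let $x\in\sigma\setminus\{z\}$. We have just seen that $D(z)\subseteq D(x)$. Conversely, let $t\in D_n(x)$, say $t\in Q(x,y')$ with $y'\in\mathcal Y$. By \eqref{eq:count}, the set $N(\delta(x,t))$ contains $h(x)+n$ members of $\Out(x)$. Since $\alpha_s\in\Out(x)$, Proposition \ref{prop:out}(c) gives $\alpha_s\in N(\delta(x,t))$ once $n$ exceeds a bound which depends only on $x$ and $s$. Then $t$ lies above $\proj_\sigma y'=z$ in $Q(x,y')$, so $t\in Q(z,y')\subseteq D(z)$. The claim follows.

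Choose $n$ so large that $D_n(o)$ is non-empty and equals $D_n(go)=gD_n(o)$ for all $g$ in a finite generating set of $G$. Then $G$ stabilizes the bounded set $D_n(o)\subseteq X'$. Hence its orbits in $X'$, and so in $X$, are bounded.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
If $G$ contains a type-preserving essential element, then (b) holds by Theorem \ref{thm:CF}. Assume that it does not.

Let $H\le G$ be finitely generated and type-preserving. Suppose that $y_p$ is full for some $p\in\beta H$. Then $H$ fixes an end by Proposition \ref{prop:fix}, and it has bounded orbits by Proposition \ref{prop:stab}. This is absurd, since $d(o,y_p)$ is unbounded. So $H$ is confined by Proposition \ref{prop:nofull}. The type-preserving elements form a subgroup of finite index, so all finitely generated subgroups of $G$ are confined.

Suppose that (a) fails. By Lemma \ref{lem:confined}, the group $G$ is not finitely generated and each finitely generated subgroup fixes a point. The fixed point sets of these subgroups form a filtering family of non-empty closed convex subsets of the Davis realization. Their intersection is empty, because (a) fails. By \cite[Theorem 1.1]{CLy}, the members of such a family in a complete finite-dimensional CAT(0) space have a common point at infinity. This point is fixed by $G$, so (c) holds.
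\end{proof}

\medskip
Alternative (c) cannot be omitted, as the following example shows.

\begin{example}
Let $W$ be the free product of three groups of order two, generated by $s_1,s_2,s_3$. Let $X$ be the building of this type in which every panel has three chambers. Its incidence graph of chambers and panels is a tree. Choose a gallery $x_0,x_1,\dots$ of type $\omega=s_1s_2s_3s_1s_2s_3\cdots$, and let $G$ be the group of type-preserving automorphisms which fix all but finitely many $x_j$. Every element of $G$ fixes a chamber, so none is essential.

The panel containing $x_j$ and $x_{j+1}$ has three branches. Exchanging the two which do not contain $x_{j+1}$ gives an element $g_j\in G$ with $\delta(x_0,g_jx_0)\ge w_j$. By Lemma \ref{lem:res}(c), the group $G$ is not confined. So it stabilizes no proper residue.
\end{example}

\section{Outlook: Buildings of arbitrary type}\label{sec:Outlook}

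We now let $X$ be any building of finite rank. Each residue of $X$ is a product of buildings of irreducible type, and a type-preserving group which stabilizes the residue acts on each factor.

\begin{corollary}\label{cor:factors}
Let $G$ be a finitely generated group of type-preserving automorphisms of $X$, and let $R$ be a $G$-invariant residue of minimal rank. If an irreducible factor of $R$ is neither spherical nor affine, then some element of $G$ acts on it as a contracting isometry.
\end{corollary}

\begin{proof}
An invariant proper residue of the factor would give an invariant proper residue of $R$. Now apply Theorem \ref{thm:main} to the factor.
\end{proof}

One motivation for the conjecture in \cite{CF} was the rigidity of higher rank lattices. Part (a) below removes the hypothesis on the Weyl group from \cite[Corollary 1.10]{CF} for type-preserving actions. Part (b) concerns the problem, raised by Marquis \cite{Mar}, whether a finitely generated group of elliptic automorphisms of a building fixes a point. It reduces this problem to affine buildings.

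\begin{corollary}
Let $\Gamma$ act on $X$ by type-preserving automorphisms. Assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item $X$ is locally finite, and $\Gamma$ is an irreducible lattice in a product of at least two groups $\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is a connected, simply connected, $k_i$-almost simple group of $k_i$-rank at least two.
\item $\Gamma$ is finitely generated and all its elements are elliptic.
\end{enumerate}
Then $\Gamma$ stabilizes a residue all of whose irreducible factors are spherical or affine. In case (b), if the Coxeter diagram has no irreducible affine subdiagram with more than two vertices, then $\Gamma$ fixes a point.
\end{corollary}

\begin{proof}
In case (a), the group $\Gamma$ has property (T), so it is finitely generated. By \cite[Corollary 1.9]{CF}, no element of $\Gamma$ acts as a rank one isometry in an action of $\Gamma$ on a proper CAT(0) space. In particular none acts as a contracting isometry. In case (b), each element has bounded orbits in every factor of an invariant residue. So the first assertion follows from Corollary \ref{cor:factors}.

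Under the last hypothesis, an affine factor of an invariant residue of minimal rank would be a tree. The group $\Gamma$ would fix a vertex of it by \cite[Section I.6.5]{Ser}, contrary to minimality. So this residue is spherical.
\end{proof}

Our method says nothing about affine factors, because (C4) and Lemma \ref{lem:cross} fail for them. They are the main obstacle to using Corollary \ref{cor:factors} for the following instance of the Tits alternative.

\begin{question}
Let $G$ be a finitely generated group acting on a building of finite rank, with chamber stabilizers of uniformly bounded order. Is $G$ virtually abelian whenever it contains no free subgroup of rank two?
\end{question}

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{BaBu} W.~Ballmann and S.~Buyalo, \emph{Periodic rank one geodesics in Hadamard spaces}, Contemp. Math. \textbf{469} (2008), 19--27.

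\bibitem{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Graduate Texts in Mathematics 231, Springer, 2005.

\bibitem{Bri} M.~R.~Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. \textbf{127} (1999), 2143--2146.

\bibitem{BH} B.~Brink and R.~B.~Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. \textbf{296} (1993), 179--190.

\bibitem{CF} P.-E.~Caprace and K.~Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. \textbf{19} (2010), 1296--1319; arXiv:0809.0470.

\bibitem{CLe} P.-E.~Caprace and J.~L\'ecureux, \emph{Combinatorial and group-theoretic compactifications of buildings}, Ann. Inst. Fourier \textbf{61} (2011), 619--672.

\bibitem{CLy} P.-E.~Caprace and A.~Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. \textbf{346} (2010), 1--21.

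\bibitem{CM} P.-E.~Caprace and T.~Marquis, \emph{Open subgroups of locally compact Kac--Moody groups}, Math. Z. \textbf{274} (2013), 291--313.

\bibitem{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem{Dav} M.~W.~Davis, \emph{Buildings are CAT(0)}, Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. 252, Cambridge Univ. Press, 1998, 108--123.

\bibitem{Deo} V.~V.~Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra \textbf{10} (1982), 611--630.

\bibitem{HLR} C.~Hohlweg, J.-P.~Labb\'e and V.~Ripoll, \emph{Asymptotical behaviour of roots of infinite Coxeter groups}, Canad. J. Math. \textbf{66} (2014), 323--353.

\bibitem{HW} R.~Hollenbach and P.~Wegener, \emph{The centralizer of a Coxeter element}, arXiv preprint, December 2019.

\bibitem{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge Univ. Press, 1990.

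\bibitem{KM} V.~A.~Kaimanovich and H.~Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. \textbf{125} (1996), 221--264.

\bibitem{Kra} D.~Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. \textbf{3} (2009), 71--171.

\bibitem{Mar} T.~Marquis, \emph{A fixed point theorem for Lie groups acting on buildings and applications to Kac--Moody theory}, Forum Math. \textbf{27} (2015), 449--466.

\bibitem{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Spe} D.~E.~Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1295--1302.

\end{thebibliography}

\end{document}
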